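\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\db}{\bar\partial}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Tightly pinched K\"ahler manifolds]{Simply connected K\"ahler manifolds with tightly pinched negative curvature are bounded domains}
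\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a simply connected complete K\"ahler manifold is biholomorphic to a bounded domain in $\Cb^d$ whenever its holomorphic sectional curvature is close enough to a negative constant. The required closeness depends only on the dimension, and the curvature need not converge at infinity. This solves the uniformization problem of Wu and Yau for almost quarter-pinched metrics. As an application we construct, in every dimension $d\geq 2$, non-symmetric bounded domains which are arbitrarily close to the ball and carry a cocompact discrete Gromov hyperbolic group of automorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a K\"ahler manifold of complex dimension $d\geq 2$, with holomorphic sectional curvature $H(g)$. We call $g$ \emph{$\epsilon$-pinched} if it is complete and
\begin{align*}
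-4-\epsilon\leq H(g)\leq -4+\epsilon
\end{align*}
on $M$. The unit ball $\Bb\subset\Cb^d$ is the only simply connected manifold with a $0$-pinched metric.

Suppose more generally that $M$ is complete and simply connected, with sectional curvature between two negative constants. A problem which goes back to H. Wu and S.T. Yau asks whether $M$ is biholomorphic to a bounded domain, or at least carries a non-constant bounded holomorphic function; see \cite{Wu67,GW79,Yau82}. Such a manifold is Stein \cite{GW79}, and D. Wu and S.T. Yau \cite{WY20} showed that its Kobayashi, Bergman and K\"ahler-Einstein metrics are comparable to $g$. J. Bland \cite{Bla85} obtained bounded holomorphic functions under additional conditions on the asymptotic behavior of the metric. However, the first question was recently answered in the negative.

\begin{theorem}[\cite{OAI26}]\label{thm:counter}
There is a contractible domain in $\Cb^3$ which has a complete K\"ahler metric with sectional curvature between two negative constants and is not biholomorphic to a bounded domain.
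\end{theorem}

This leaves open whether \emph{some} amount of pinching forces a bounded realization. R. Greene and S. Krantz proved that a simply connected manifold with an $\epsilon$-pinched metric for every $\epsilon>0$ is the ball; see \cite[Theorem 10.1]{BGZ}. Their theorem gives no information for one fixed $\epsilon$. F. Bracci, H. Gaussier and A. Zimmer \cite[Theorem 1.4]{BGZ} did treat a fixed $\epsilon$: they showed that tight pinching near the boundary of a bounded convex domain with $C^{2,\alpha}$ boundary implies strong pseudoconvexity. In their setting the embedding in $\Cb^d$ is given in advance.

Our main theorem produces the embedding. For small $\epsilon$, an $\epsilon$-pinched metric has negative sectional curvature. So if $M$ is simply connected, it has a compactification $\overline M$ by geodesic rays, which is a closed topological ball.

\begin{theorem}\label{thm:main}
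For every $d\geq2$ and $\delta\in(0,1)$ there exists $\epsilon=\epsilon(d,\delta)>0$ with the following property. If $M$ is a simply connected complex manifold of dimension $d$ with an $\epsilon$-pinched K\"ahler metric and $o\in M$, then there is a biholomorphism $F$ from $M$ onto a domain $\Omega\subset\Cb^d$ such that:
\begin{enumerate}
\item $F(o)=0$ and $(1-\delta)\Bb\subset\Omega\subset\Bb$,
\item $F$ extends to a homeomorphism $\overline M\to\overline\Omega$.
\end{enumerate}
\end{theorem}

\begin{rem}\
\begin{enumerate}
\item To our knowledge, even the existence of one non-constant bounded holomorphic function was not known under this hypothesis.
\item Since $o$ is arbitrary, part (1) says that the squeezing function of $M$ is at least $1-\delta$. In particular the Carath\'eodory metric is complete and is at least $1-\delta$ times the Kobayashi metric.
\item There is a converse. If the squeezing function of a bounded domain is at least $1-\delta$, then a multiple of its Bergman metric is $\epsilon$-pinched, with $\epsilon\to0$ as $\delta\to0$ \cite{Yeu09,Zha17}.
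\end{enumerate}
\end{rem}

A K\"ahler curvature tensor with sectional curvatures in $[-4,-1]$ has constant holomorphic sectional curvature $-4$ \cite{Ber60}. By compactness, curvature tensors which almost satisfy the first condition almost satisfy the second. Hence Theorem~\ref{thm:main} has the following consequence, which by Theorem~\ref{thm:counter} fails for large $\epsilon$.

\begin{corollary}
For every $d\geq2$ there exists $\epsilon>0$ such that every simply connected complete K\"ahler manifold of dimension $d$ with sectional curvature in $[-4-\epsilon,-1]$ is biholomorphic to a bounded domain in $\Cb^d$.
\end{corollary}

The domain in Theorem~\ref{thm:main} need not be biholomorphic to the ball, as small smooth perturbations of $\Bb$ show. Our second result says that this remains so in the presence of a cocompact group.

\begin{theorem}\label{thm:examples}
For every $d\geq2$ and $\delta\in(0,1)$ there is a domain $\Omega$ with $(1-\delta)\Bb\subset\Omega\subset\Bb$ such that:
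\begin{enumerate}
\item $\overline\Omega$ is homeomorphic to $\overline\Bb$, and the squeezing function of $\Omega$ is at least $1-\delta$,
\item some discrete Gromov hyperbolic group $\Gamma\leq\Aut(\Omega)$ acts cocompactly on $\Omega$,
\item $\Omega$ is not biholomorphic to a bounded symmetric domain.
\end{enumerate}
\end{theorem}

By contrast, a bounded convex domain with a compact quotient is symmetric, by a theorem of S. Frankel \cite{Fra89}. The non-symmetric examples previously known to us come from Kodaira fibrations and related families of curves. The quotients in Theorem~\ref{thm:examples} are variants of the negatively curved manifolds of G.D. Mostow and Y.T. Siu \cite{MS80}. The groups $\Gamma$ have torsion, and we do not prove that they are virtually torsion-free.

Our argument does not give a useful value of $\epsilon$, so we ask the following.

\begin{question}
For a given $d$, what is the supremum of the $a$ such that every simply connected complete K\"ahler $d$-fold with sectional curvature in $[-a,-1]$ is a bounded domain?
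\end{question}

Section~\ref{sec:outline} describes the proof of Theorem~\ref{thm:main} and states its main steps. Section~\ref{sec:prel} collects notation and classical estimates. In Section~\ref{sec:group} we study the group of coordinate changes that we use, and in Section~\ref{sec:charts} we construct local charts. Section~\ref{sec:linear} solves a linear gluing problem on the ball, which is applied in Section~\ref{sec:correct} to make the charts compatible. Theorems~\ref{thm:main} and~\ref{thm:examples} are proved in Sections~\ref{sec:main} and~\ref{sec:examples}.

\section{Outline of the proof of Theorem~\ref{thm:main}}\label{sec:outline}

Our use of tight pinching has a precedent in the method of \cite{BGZ}, which rests on Frankel's affine rescaling \cite{Fra91}. There a convex domain is viewed from points near its boundary and each view is normalized by an affine map. The normalized views form a compact family, and tight pinching forces them to resemble the ball. Here pinching provides the views, and we reconstruct the ambient $\Cb^d$ from them.

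Until the end of Section~\ref{sec:main}, $M$ is simply connected and $\epsilon$-pinched, with $\epsilon$ small and a base point $o$. The ball has its $0$-pinched metric. In both spaces $B(x,R)$ is a metric ball, and $r$ is the distance to the base point, which in $\Bb$ is the origin.

\begin{definition}
A holomorphic map $\sigma$ from an open set $V\subset M$ to $\Bb$ is \emph{$\theta$-standard} if for all $y,y'\in V$
\begin{align*}
\abs{\dist(\sigma(y),\sigma(y'))-\dist(y,y')}\leq\theta\quad\text{and}\quad\abs{r(\sigma(y))-r(y)}\leq\theta.
\end{align*}
\end{definition}

\begin{proposition}\label{prop:charts}
Given $R,\theta>0$, if $\epsilon$ is small enough in terms of $d,R,\theta$, then every ball $B(x,R)\subset M$ has an injective $\theta$-standard map.
\end{proposition}

On overlaps these charts agree up to a unitary map and a small error. We want to remove the error by a perturbation which is small at every scale. Affine changes of coordinates are not the right class for this. The affine rescalings of $\Bb$ converge to a Siegel domain, whose dilations $(\zeta,\xi)\mapsto(\tau^2\zeta,\tau\xi)$ commute with the shears $(\zeta,\xi)\mapsto(\zeta+Q(\xi),\xi)$, where $Q$ is a quadratic form. Errors of this type therefore accumulate from one scale to the next. The same resonance occurs in the normal forms of \cite{GK98}. The following class absorbs it at all boundary points simultaneously.

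\begin{definition}
A \emph{$G$-map} is a holomorphic map on a connected open subset of $\Cb^d$ of the form
\begin{align*}
Z\mapsto\frac{AZ}{\sqrt{1+Q(Z)}},
\end{align*}
where $A\in\mathrm{GL}_d(\Cb)$, $Q$ is a complex quadratic form, and the root is a non-vanishing holomorphic branch.
\end{definition}

\begin{definition}
A \emph{$\theta$-atlas} is a family of $\theta$-standard maps $F_x:B(x,3)\to\Bb$, indexed by $x\in M$. It has \emph{defect at most $\eta$} if, whenever $\dist(x,y)\leq3$, there is a $G$-map $g_{xy}$ with
\begin{align*}
\dist(F_x,g_{xy}\circ F_y)\leq\eta\quad\text{on }B(x,3)\cap B(y,3).
\end{align*}
It is \emph{exact} if this holds with $\eta=0$.
\end{definition}

The main step is the following.

\begin{theorem}\label{thm:exact}
Given $\theta>0$, if $\epsilon$ is small enough in terms of $d$ and $\theta$, then $M$ has an exact $\theta$-atlas.
\end{theorem}

To prove it we solve the linearized problem on large regions of $\Bb$, with a bound independent of the size of the region (Theorem~\ref{thm:linear}). Averaging these solutions with slowly varying weights halves the defect, and we iterate. The weights are the usual ones showing that a negatively curved space has Yu's property A \cite{Yu00}.

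Finally we continue $F_o$ analytically over $M$. The changes of chart contract along geodesics issuing from $o$, and this makes the continuation bounded and injective.

\section{Preliminaries}\label{sec:prel}

We use the following conventions.
\begin{enumerate}
\item $\norm{\cdot}$ is the Euclidean norm, $Z=(Z_1,Z')\in\Cb\times\Cb^{d-1}$, and $\rho(Z)=1-\norm{Z}^2$.
\item $C$ and $O(\cdot)$ denote bounds depending only on $d$, while $C_R$ may also depend on $R$. Their values can change from line to line.
\item For $x\in M$ and $t\geq0$, $x_t$ is the point of the geodesic $[o,x]$ with $r(x_t)=\max\{r(x)-t,0\}$.
\end{enumerate}

The K\"ahler form of $\Bb$ is a fixed multiple of $i\partial\db\log(1/\rho)$. At $p=te_1$ with $0\leq t<1$, the length of a vector $v$ is given by
\begin{equation}\label{eq:norm}
\abs{v}_p^2=\frac{\abs{v_1}^2}{\rho(p)^2}+\frac{\norm{v'}^2}{\rho(p)}.
\end{equation}
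The affine map $Z\mapsto(\zeta,\xi)=\big((Z_1-t)/\rho(p),Z'/\sqrt{\rho(p)}\big)$ takes this norm to the Euclidean one. It takes $\Bb$ to the convex domain
\begin{align*}
2t\operatorname{Re}\zeta+(1-t^2)\abs{\zeta}^2+\norm{\xi}^2<1.
\end{align*}
These domains and their metrics form a compact family, parametrized by $t\in[0,1]$. Consequently, on $B(p,R)$ the distance is comparable to $\abs{\,\cdot-\cdot\,}_p$, and Cauchy and Taylor estimates hold in the norm $\abs{\cdot}_p$, with constants independent of $p$. We use this throughout. When an estimate on a bounded neighborhood of $p$ does not name a norm, the norm is $\abs{\cdot}_p$. Chaining unit balls gives
\begin{equation}\label{eq:growth}
\abs{v}_q\leq Ce^{C\dist(p,q)}\abs{v}_p.
\end{equation}
If $p\in[0,q]$, then \eqref{eq:norm} and $\rho=\cosh^{-2}r$ give
\begin{equation}\label{eq:contract}
\abs{q-p}_p\leq1\quad\text{and}\quad\abs{v}_p\leq2e^{-\dist(p,q)}\abs{v}_q.
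\end{equation}

By polarization, the curvature tensor of $M$ is within $O(\epsilon)$ of the model tensor. So we may assume that its sectional curvatures lie in $[-5,-1/4]$. Triangle comparison \cite{BH99} gives the following facts, in $M$ and in $\Bb$.
\begin{itemize}
\item[(a)] If $\dist(x,y)\leq6$ and $t\geq6$, then $\dist(x_{t+r(x)-r(y)},y_t)\leq Ce^{-t/2}$.
\item[(b)] As $r(x)+\dist(x,y)-r(y)\to0$, the distance from $x$ to the geodesic joining the base point to $y$ tends to $0$ uniformly.
\item[(c)] As the angle at $x$ between the base point and $y$ tends to $\pi$, the quantity $r(x)+\dist(x,y)-r(y)$ tends to $0$ uniformly.
\end{itemize}

We also need H\"ormander's estimate; see \cite[Chapter VIII]{Dem}.

\begin{theorem}\label{thm:hor}
Let $(D,\omega)$ be a Stein K\"ahler manifold and $\varphi$ a smooth function with $i\partial\db\varphi+\Ric\geq c\,\omega$, where $c>0$. If $\alpha$ is a $\db$-closed $(0,1)$-form in $L^2(e^{-\varphi}dV)$, then $\db u=\alpha$ is solvable, and the solution of least norm satisfies
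\begin{align*}
\int_D\abs{u}^2e^{-\varphi}dV\leq\frac Cc\int_D\abs{\alpha}^2e^{-\varphi}dV.
\end{align*}
\end{theorem}

\section{The group of coordinate changes}\label{sec:group}

Let $\mathbb P$ be the weighted projective space of classes $[Z,W]=[\lambda Z,\lambda^2W]$, where $(Z,W)\in(\Cb^d\times\Cb)\setminus\{0\}$. Let $G$ be the group of maps $[Z,W]\mapsto[AZ,W+Q(Z)]$, and put $\pi(Z)=[Z,1]$. Then $\pi(Z)=\pi(\tilde Z)$ if and only if $\tilde Z=\pm Z$. A holomorphic map $g$ is a $G$-map exactly when $\pi\circ g=\gamma\circ\pi$ for some $\gamma\in G$. So $G$-maps are locally invertible, and compositions and local inverses of $G$-maps are $G$-maps. Unitary maps are $G$-maps.

The Lie algebra of $G$ is the space $\gf$ of vector fields $X(Z)=AZ+Q(Z)Z$, where now $A$ is any matrix. We regard vector fields as $\Cb^d$-valued maps and set
\begin{align*}
\norm{X}_p=\sup\{\abs{X(Z)}_p:\abs{Z-p}_p\leq1\}.
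\end{align*}
Elements of $\gf$ are polynomials of degree at most three. Hence $\norm{X}_p$ is comparable to the supremum of $\abs{X}_p$ on any ball of fixed radius at bounded distance from $p$, uniformly in $p$. If $\norm{X}_p$ is small in terms of $R$, then the time-one map $\exp X$ is a $G$-map defined on $\{\abs{Z-p}_p<R\}$, and there
\begin{equation}\label{eq:exp}
\abs{\exp X(Z)-Z-X(Z)}_p\leq C_R\norm{X}_p^2.
\end{equation}

\begin{lemma}\label{lem:log}
There is $c=c(d)>0$ such that the following holds. If $g$ is a $G$-map on $B(p,1/2)$ and $\abs{g(Z)-Z}_p\leq\theta\leq c$ there, then $g=\exp X$ with $X\in\gf$ and $\norm{X}_p\leq C\theta$.
\end{lemma}

\begin{proof}
After passing to a smaller ball of fixed radius and rotating, we may assume that $p=te_1$ with $r(p)\geq1/4$. Consider the coordinates
\begin{align*}
z=\frac{Z'}{\sqrt{\rho(p)}\,Z_1},\qquad w=\frac{Z_1^{-2}-t^{-2}}{\rho(p)}.
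\end{align*}
By \eqref{eq:norm} they are uniformly bi-Lipschitz on a ball of fixed radius about $p$. In these coordinates $G$ is the group of maps
\begin{align*}
(z,w)\mapsto\left(\frac{Bz+\beta}{\ell(z)},\ \frac{c'w+q(z)}{\ell(z)^2}\right),
\end{align*}
where $\ell$ is affine, the first component is a projective transformation, $c'\neq0$ and $\deg q\leq2$. This description does not depend on $p$. If we normalize $\ell(0)=1$, the coefficients are smooth functions of the $2$-jet at $0$, near the jet of the identity. So the coefficients of $g$ are within $O(\theta)$ of those of the identity, and $g=\exp X$ near $p$ with $\norm{X}_p=O(\theta)$. The equality persists on the original ball by the identity theorem.
\end{proof}

At the boundary point $e_1$, give $Z_1-1$ weight $2$ and $Z_2,\dots,Z_d$ weight $1$. Give $\partial_1$ weight $-2$ and $\partial_2,\dots,\partial_d$ weight $-1$. The next lemma is the reason for our choice of $G$.

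\begin{lemma}\label{lem:weights}
Every monomial vector field of weight at most $0$ differs from an element of $\gf$ by a polynomial field all of whose terms have positive weight.
\end{lemma}

\begin{proof}
Let $j,k\geq2$ and $\Rc=\sum_iZ_i\partial_i$. The monomials in question are
\begin{align*}
\partial_j,\quad Z_k\partial_j,\quad Z_j\partial_1,\quad Z_jZ_k\partial_1,\quad(Z_1-1)\partial_1,\quad\partial_1.
\end{align*}
Modulo terms of positive weight they equal, in this order,
\begin{align*}
Z_1\partial_j,\quad Z_k\partial_j,\quad Z_j\partial_1,\quad Z_jZ_k\Rc,\quad\tfrac12(Z_1^2-1)\Rc,\quad Z_1\partial_1-\tfrac12(Z_1^2-1)\Rc.
\end{align*}
All of these lie in $\gf$.
\end{proof}

\section{Standard charts: Proof of Proposition~\ref{prop:charts}}\label{sec:charts}

\begin{proof}[Proof of Proposition~\ref{prop:charts}]
We first ignore the condition on $r$. Here $o(1)$ refers to $\epsilon\to0$ with $R$ fixed. Identify $T_xM$ unitarily with $T_0\Bb$ and let $e=\exp_0\circ\exp_x^{-1}:M\to\Bb$. Compare the Jacobi equations of $M$ and $\Bb$ in parallel unitary frames. This shows that on $B(x,R+3)$ the differential of $e$ is within $o(1)$ of a complex linear isometry. So $e$ distorts distances there by $o(1)$, and $\abs{\db e}=o(1)$.

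The function $\dist(x,\cdot)^2$ is uniformly strictly plurisubharmonic, so $B(x,R+3)$ is Stein. Theorem~\ref{thm:hor}, with a multiple of this function as weight, gives $u$ with $\db u=\db e$ and $\norm{u}_{L^2}=o(1)$. The map $\sigma=e-u$ is holomorphic, hence harmonic, and is bounded in $L^2$. By the mean value inequality and the gradient estimate \cite{CY75}, it is $C_R$-Lipschitz on $B(x,R+2)$. Thus $u$ is $C_R$-Lipschitz there as well, and so $u=o(1)$ uniformly on $B(x,R+1)$.

Over each point of $\sigma(B(x,R))$, the restriction of $\sigma$ to $B(x,R+1)$ has the same degree as $e$, namely one. The fiber is a compact analytic subset of a Stein manifold, so it is finite, and each of its points has positive multiplicity. Therefore $\sigma$ is injective on $B(x,R)$.

Now let $L$ be large and apply the above on $B(x,R+L)$, with distortion at most $\theta/4$. Compose $\sigma$ with an automorphism of $\Bb$ so that $r(\sigma(x_L))=r(x_L)$ and $\sigma(x_L)\in[0,\sigma(x)]$. If $x_L=o$, we are done. Otherwise, for $y\in B(x,R)$, the angle at $x_L$ between $o$ and $y$ tends to $\pi$ as $L\to\infty$. The same holds for the corresponding angle in $\Bb$. By (c), for $L$ large in terms of $R$ and $\theta$,
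\begin{align*}
\abs{r(y)-r(x_L)-\dist(x_L,y)}\leq\theta/4,
\end{align*}
and likewise in $\Bb$. Hence $\sigma$ is $\theta$-standard on $B(x,R)$.
\end{proof}

An injective $\theta$-standard map is open, and it sends a relatively compact ball $B(y,t)$ of its domain onto a set containing $B(\sigma(y),t-\theta)$. Standard maps are almost unique, in the following sense.

\begin{lemma}\label{lem:unitary}
For every $\kappa>0$ there is $\theta=\theta(d,\kappa)>0$ such that the following holds. If $\sigma$ is injective and $\theta$-standard on $B(x,4)$, and $F$ is $\theta$-standard on $B(x,3)$, then $\dist(UF,\sigma)\leq\kappa$ on $B(x,3)$ for some unitary map $U$.
\end{lemma}

\begin{proof}
Consider a sequence of such data with $\theta_j\to0$. Normalize $F_j\circ\sigma_j^{-1}$ by automorphisms on both sides, so that $\sigma_j(x_j)$ and $F_j(x_j)$ become $0$. A subsequence converges to a holomorphic distance preserving map of $B(0,3)$, which is unitary. So there are $\alpha_j\in\Aut(\Bb)$ with $\dist(\alpha_jF_j,\sigma_j)\to0$ on $B(x_j,2)$. The same then holds on $B(x_j,3)$, because a point of $\Bb$ is determined by its distances to the points of an open set.

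Let $p_j=F_j(x_j)$. Then $r\circ\alpha_j-r\to0$ uniformly on $B(p_j,2)$. We may assume that $r(p_j)\leq1$ for all $j$, or that $r(p_j)>1$ for all $j$. In the first case $\alpha_j(0)\to0$, so $\alpha_j$ is asymptotically unitary.

In the second case, after composing with unitary maps, $p_j$ lies on the positive $e_1$-axis and $\dist(\alpha_jp_j,p_j)\to0$. By (b), $\alpha_j$ also moves the point of $[0,p_j]$ at distance $1$ from $p_j$ by an amount tending to $0$. Conjugate $\alpha_j$ by the translation along the axis which takes $p_j$ to $0$. A subsequence converges to an automorphism fixing two points of the axis, that is, to an element of $\mathrm U(d-1)$. This group commutes with the translations. So in both cases $\alpha_j$ is asymptotic on $B(p_j,4)$ to a unitary map, which proves the lemma.
\end{proof}

\section{A linear problem on the ball}\label{sec:linear}

For $q=te_1$ with $r(q)\geq1/10$, define
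\begin{align*}
\Pi_b(q)=\left\{\lambda\cdot(1,z):\abs{\lambda-t}<b\rho(q),\ \norm{z}<b\sqrt{\rho(q)}\right\}.
\end{align*}
For other $q$ with $r(q)\geq1/10$, define $\Pi_b(q)$ by a unitary rotation. Fix a small $b=b(d)$ such that $\Pi_{10b}(q)\subset B(q,1/20)$. Then fix $s=s(d)\in(0,b)$ such that $B(q,2s)\subset\Pi_b(q)$, and such that $\Pi_b(q)\subset\Pi_{10b}(p)$ whenever $r(p)\geq1$ and $q\in B(p,s)$.

\begin{theorem}\label{thm:linear}
Let $R\geq1$, and let $p=0$ or $r(p)\geq1$. Suppose that holomorphic maps $v_q:B(q,2)\to\Cb^d$ are given for $q\in B(p,R+4)$. Assume that whenever $\dist(q,q')\leq2$ there is $X\in\gf$ with
\begin{equation}\label{eq:hyp}
\abs{v_q-v_{q'}-X}_q\leq1\quad\text{on }B(q,2)\cap B(q',2).
\end{equation}
Let $\Sigma$ be the set of $q\in B(p,R)$ such that $[0,q]$ meets $B(p,s)$. Then there are a holomorphic map $\Psi$, defined on $B(p,2s)\cup\bigcup_{q\in\Sigma}B(q,s)$, and fields $X_q\in\gf$, such that
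\begin{align*}
\abs{v_p-\Psi}_p\leq C\ \text{ on }B(p,2s),\qquad\abs{v_q-\Psi-X_q}_q\leq C\ \text{ on }B(q,s)
\end{align*}
for all $q\in\Sigma$. The constant $C$ does not depend on $R$ or $p$.
\end{theorem}

The idea is to differentiate many times, glue the derivatives, and integrate back as in the Hardy--Littlewood lemma. Let $m=m(d)\geq4$ be an integer to be chosen. Let
\begin{align*}
P=\Rc(\Rc-1)\cdots(\Rc-m+1)
\end{align*}
act on each component of a $\Cb^d$-valued map. On a line through $0$ with linear parameter $\lambda$, we have $P=\lambda^m(d/d\lambda)^m$. In particular $P$ annihilates $\gf$. Put $D=B(p,R+3)$, which is a convex set.

\begin{lemma}\label{lem:glue}
If $m$ is large enough, there is a holomorphic map $E:D\to\Cb^d$ with
\begin{equation}\label{eq:E}
\rho(q)^m\abs{E-Pv_q}_q\leq C\quad\text{on }B(q,1/2)
\end{equation}
for every $q\in B(p,R+2)$.
\end{lemma}

\begin{proof}
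Take a partition of unity $\{\chi_i\}$ on $D$ with bounded multiplicity and bounded gradients, where $\chi_i$ is supported in a ball $B(q_i,1/2)$. Put $E_0=\sum\chi_iPv_{q_i}$ and $\alpha=\db E_0$. Since $\abs{Z}_Z\leq1/\rho(Z)$, the Cauchy estimates and \eqref{eq:hyp} give
\begin{align*}
\rho^m\abs{E_0-Pv_q}\leq C\ \text{ on }B(q,1)\cap D,\qquad\rho^m\abs{\alpha}\leq C\ \text{ on }D.
\end{align*}
Here norms are taken at the variable point. Let $\varphi=2m\log(1/\rho)$, and let $u$ be the componentwise least solution of $\db u=\alpha$ in $L^2(D,e^{-\varphi}dV)$.

We estimate $u$ by the twisting argument of \cite{Del98,BC00}. Fix $q$ and put $\psi=A\log\cosh^2\dist(q,\cdot)$. The gradient and complex Hessian of $\psi$ are $O(A)$. Let $\ell$ be a linear functional on $\Cb^d$. Then $\ell(u)e^{-\psi}$ is orthogonal to the holomorphic functions in $L^2(e^{-(\varphi-\psi)}dV)$, so it is the least solution of its own $\db$-equation. For $m$ large in terms of $A$, Theorem~\ref{thm:hor} gives
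\begin{align*}
\int_D\abs{\ell(u)}^2e^{-\varphi-\psi}dV\leq\frac{C_0}m\int_D\abs{\ell(\alpha)-\ell(u)\db\psi}^2e^{-\varphi-\psi}dV,
\end{align*}
with $C_0$ independent of $m$ and $A$. If $m$ is large enough, the term containing $\ell(u)$ on the right can be absorbed.

Sum over a basis of functionals which is orthonormal for $\abs{\cdot}_q$, and use \eqref{eq:growth}. We obtain
\begin{align*}
\int_D\abs{u}_q^2\rho^{2m}e^{-\psi}dV\leq C\int_\Bb e^{(C_1-2A)\dist(q,\cdot)}dV,
\end{align*}
where $C_1$ is independent of $m$ and $A$. Choose $A=A(d)$ so that the last integral converges, and then choose $m$. The map $E=E_0-u$ is holomorphic, and $\rho(q)^m\abs{E-Pv_q}_q$ is bounded in $L^2(B(q,1))$. The mean value inequality gives \eqref{eq:E}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We first solve $P\Psi=E$.

Suppose that $p=0$. The Taylor polynomial of degree less than $m$ of $Pv_0$ at $0$ vanishes. So by \eqref{eq:E}, that of $E$ has bounded coefficients. We subtract it from $E$, which preserves \eqref{eq:E}. Now solve $P\Psi=E$ on $D$ by power series, giving $\Psi$ the same Taylor coefficients as $v_0$ in degrees less than $m$. Taylor's formula on lines and the Schwarz lemma show that $v_0-\Psi=O(1)$ on $B(0,1/2)$.

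Suppose that $p=te_1$ with $r(p)\geq1$. Consider the set of points $\lambda\cdot(1,z)\in D$ with $\operatorname{Re}\lambda>0$ and $\norm{z}<10b\sqrt{\rho(p)}$. For each $z$, its slice is convex and contains $\lambda=t$. So on this set we can solve $\lambda^m\partial_\lambda^m\Psi=E$, giving $\Psi$ the same Cauchy data as $v_p$ at $\lambda=t$. By \eqref{eq:E} and Taylor's formula, $v_p-\Psi=O(1)$ on $\Pi_{10b}(p)$.

This proves the first estimate. Now fix $q\in\Sigma$. If $p=0$ and $r(q)\leq1/10$, the second estimate follows from \eqref{eq:hyp}. Otherwise choose $q_0\in[0,q]$, with $r(q_0)=1/10$ if $p=0$ and with $q_0\in B(p,s)$ if $p\neq0$. Let $q_0,\dots,q_N=q$ be successive points of $[q_0,q]$ at distance $b/2$, the last step possibly being shorter.

Put $\Pi_i=\Pi_b(q_i)$ and $\rho_i=\rho(q_i)$. Every $\Pi_i$ lies in the union of the complex lines through $0$ which meet $\Pi_0$, and so lies in the domain of $\Psi$. After a rotation, $q_i=t_ie_1$.

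Let $k_i$ be the Taylor polynomial of degree less than $m$, in $\lambda$ at $t_i$, of $v_{q_i}-\Psi$. Its coefficients are holomorphic functions on $\{\norm{z}<b\sqrt{\rho_i}\}$. By \eqref{eq:E},
\begin{equation}\label{eq:k}
\abs{v_{q_i}-\Psi-k_i}_{q_i}\leq C\quad\text{on }\Pi_i.
\end{equation}
Put $k_{-1}=0$. By \eqref{eq:hyp}, \eqref{eq:k} and the first part of the proof, there are $X_i\in\gf$ such that $e_i=k_i-k_{i-1}-X_i$ satisfies $\abs{e_i}_{q_i}\leq C$ for $\abs{\lambda-t_i}<b\rho_i/2$ and $\norm{z}<b\sqrt{\rho_i}$. But $e_i$ is a polynomial in $\lambda$ of degree less than $m$. Hence
\begin{equation}\label{eq:e}
\abs{e_i}_{q_i}\leq C\quad\text{for }\abs{\lambda-1}<2\rho_i,\ \norm{z}<b\sqrt{\rho_i}.
\end{equation}

\medskip
\noindent\textbf{Claim.} There is $Y_i\in\gf$ with $\abs{e_i-Y_i}_q\leq C\sqrt{\rho_N/\rho_i}$ on $\Pi_N$.

\medskip
\noindent\emph{Proof of Claim.} Let $\tau=\sqrt{\rho_N/\rho_i}$. If $\tau$ is bounded below, take $Y_i=0$ and use \eqref{eq:e}. So assume that $\tau$ is small. The bound \eqref{eq:e} holds on
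\begin{align*}
\Delta=\{\abs{Z_1-1}<\rho_i/2,\ \norm{Z'}<b\sqrt{\rho_i}/2\}.
\end{align*}
The set $\Pi_N$ lies in the image of $\Delta$ under the weighted dilation about $e_1$ of ratio $C\tau$. Expand $e_i$ at the boundary point $e_1$. By the Schwarz lemma for this dilation and \eqref{eq:norm}, the part of positive weight has $\abs{\cdot}_q$-norm $O(\tau)$ on $\Pi_N$.

By the Cauchy estimates, a monomial of weight $-j\leq0$ has coefficient $O(\rho_i^{j/2})=O(1)$. Replace each such monomial by the element of $\gf$ from Lemma~\ref{lem:weights}. This costs a bounded multiple of a fixed polynomial field of positive weight, whose $\abs{\cdot}_q$-norm on $\Pi_N$ is $O(\sqrt{\rho_N})=O(\tau)$. The Claim follows.

\medskip
We have $k_N=\sum_i(X_i+e_i)$ and $\sqrt{\rho_N/\rho_i}\leq2e^{-\dist(q_i,q)}$. Summing a geometric series shows that $k_N$ is within $O(1)$ of $X_q=\sum_i(X_i+Y_i)$ on $\Pi_N$. Since $B(q,s)\subset\Pi_N$, the theorem follows from \eqref{eq:k}.
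\end{proof}

\section{Correcting an atlas: Proof of Theorem~\ref{thm:exact}}\label{sec:correct}

In this section $\{F_x\}$ is a $\theta$-atlas with defect at most $\eta$. We fix a large $R$, and $o(1)$ denotes a quantity which tends to $0$ as $\theta,\eta,\epsilon\to0$ with $R$ fixed. The constant $C$ never depends on $R$. In particular we may assume that $C_R\cdot o(1)\leq1$.

\begin{lemma}\label{lem:develop}
Let $a\in M$, and let $\sigma$ be an injective $o(1)$-standard map on $B(a,R+10)$. For $x\in B(a,R)$ there are $G$-maps $h_x=\exp Y_x\circ U_x$, with $U_x$ unitary, $\norm{Y_x}_{\sigma(x)}=o(1)$ and $Y_a=0$, such that the maps $f_x=h_x\circ F_x$ have the following properties:
\begin{enumerate}
\item $\dist(f_x,\sigma)=o(1)$ on $B(x,3)$,
\item if $\dist(x,y)\leq3$, there is $X_{xy}\in\gf$ with $\norm{X_{xy}}_{\sigma(x)}\leq C_R\eta$ and
\begin{align*}
\abs{f_x-f_y-X_{xy}\circ\sigma}_{\sigma(x)}\leq C\eta\quad\text{on }B(x,3)\cap B(y,3).
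\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:unitary}, after composing each $F_x$ with a unitary map $U_x$, we may assume that $\dist(F_x,\sigma)=o(1)$. By Lemma~\ref{lem:log}, each $g_{xy}$ is then the exponential of a field of norm $o(1)$. Hence any composition of at most $C_R$ of these maps and their inverses is defined on $B(\sigma(a),R+10)$, and is within $o(1)$ of the identity there. We take $g_{xx}$ to be the identity.

Divide $[a,x]$ into $N=\lceil2R\rceil$ equal parts by points $a=x^0,\dots,x^N=x$, and put
\begin{align*}
h_x=g_{x^0x^1}\circ\cdots\circ g_{x^{N-1}x^N}.
\end{align*}
This gives (1), and $h_x$ has the required form by Lemma~\ref{lem:log}.

If $\dist(x,y)\leq3$, then $\dist(x^i,y^i)\leq3$ by convexity of the distance. The balls of radius $3$ about $x^i,x^{i+1},y^i,y^{i+1}$ contain a common unit ball. On this ball, both
\begin{align*}
g_{x^ix^{i+1}}\circ g_{x^{i+1}y^{i+1}}\quad\text{and}\quad g_{x^iy^i}\circ g_{y^iy^{i+1}}
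\end{align*}
carry $F_{y^{i+1}}$ to within $O(\eta)$ of $F_{x^i}$. By Lemma~\ref{lem:log}, they differ by the exponential of a field of norm $O(\eta)$. Combining the $N$ relations gives $h_x\circ g_{xy}=\exp X_{xy}\circ h_y$ with $\norm{X_{xy}}_{\sigma(x)}\leq C_R\eta$. Therefore $f_x=\exp X_{xy}\circ f_y+O(\eta)$. Now (2) follows from \eqref{eq:exp} and (1).
\end{proof}

We next define the weights. Let $\Ac$ be a maximal $s/8$-separated subset of $M$. Since the curvature is bounded, there is a partition of unity $\{\chi_a\}_{a\in\Ac}$, with $\chi_a$ supported in $B(a,s/4)$ and $\sum_a\abs{\chi_a(x)-\chi_a(y)}\leq C\dist(x,y)$. For large $T$ put
\begin{align*}
\psi_a(x)=\frac1T\int_T^{2T}\chi_a(x_t)\,dt.
\end{align*}
Then $\sum_a\psi_a=1$. By (a),
\begin{equation}\label{eq:folner}
\sum_a\abs{\psi_a(x)-\psi_a(y)}\leq\frac CT\quad\text{if }\dist(x,y)\leq3.
\end{equation}
Let $S_a$ be the closed $3$-neighborhood of $\{\psi_a>0\}$, and take $R=2T+30$.

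\begin{lemma}\label{lem:local}
For each $a\in\Ac$ there are holomorphic maps $F^a_x:B(x,3)\to\Bb$, for $x\in S_a$, such that:
\begin{enumerate}
\item $\dist(F_x^a,F_x)\leq C\eta$,
\item if $x,y\in S_a$ and $\dist(x,y)\leq3$, then $F^a_x=g^a_{xy}\circ F^a_y$ on the overlap, for a $G$-map $g^a_{xy}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\sigma$ by Proposition~\ref{prop:charts}, and let $h_x,f_x$ be as in Lemma~\ref{lem:develop}. Put $p=\sigma(a)$ if $r(a)\geq2$, and $p=0$ otherwise. Apply Theorem~\ref{thm:linear} with radius $2T+10$ to the maps $v_{\sigma(z)}=f_z\circ\sigma^{-1}$, with $C\eta$ in place of $1$ in \eqref{eq:hyp}. We obtain $\Psi$ and fields $X_q$. Put $\Phi=\Psi\circ\sigma$, and write $X_z$ for $X_{\sigma(z)}$.

Let $x\in S_a$ and $z\in B(x,3)$. By (a), the geodesic $[o,z]$ meets $B(a,s/2)$ when $T$ is large. So $\sigma(z)\in\Sigma$, by (b) if $p\neq0$ and trivially if $p=0$. Hence
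\begin{align*}
f_x-\Phi-(X_{xz}+X_z)\circ\sigma=O(\eta)\quad\text{on }B(x,3)\cap B(z,s/2).
\end{align*}
Move from $x$ to $z$ along a geodesic in steps of length at most $s/8$. Consecutive sets of this form contain a common ball of radius $s/16$. So the corresponding fields differ by $O(\eta)$, and
\begin{equation}\label{eq:full}
f_x-\Phi-X_x\circ\sigma=O(\eta)\quad\text{on }B(x,3).
\end{equation}

By Lemma~\ref{lem:develop}(2), neighboring maps $v_q$ differ by at most $C_R\eta$. Also $v_p-\Psi=O(\eta)$ on $B(p,2s)$. Chaining along the radial segment from $B(p,s)$ to $\sigma(x)$, which lies in $\Sigma$, gives $\norm{X_x}_{\sigma(x)}\leq C_R\eta$. In particular $\Phi-\sigma=o(1)$ on $B(x,3)$. By \eqref{eq:exp} and \eqref{eq:full}, we get $f_x=\exp X_x\circ\Phi+O(\eta)$. So the maps
\begin{align*}
F_x^a=h_x^{-1}\circ\exp X_x\circ\Phi
\end{align*}
have both properties.
\end{proof}

\begin{proposition}\label{prop:halve}
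There is $\theta_0=\theta_0(d)>0$ such that the following holds if $\theta,\eta,\epsilon\leq\theta_0$. There is a $(\theta+C\eta)$-atlas $\{F'_x\}$ with defect at most $\eta/2$ and $\dist(F'_x,F_x)\leq C\eta$ for all $x$.
\end{proposition}

\begin{proof}
Define $F'_x=\sum_a\psi_a(x)F^a_x$. This is a finite convex combination with constant coefficients. So it is holomorphic, and it is within $C\eta$ of $F_x$.

Let $\dist(x,y)\leq3$. If $\psi_a(x)+\psi_a(y)>0$, then $x,y\in S_a$. By Lemmas~\ref{lem:unitary} and~\ref{lem:log}, $g=g_{xy}$ and $g^a_{xy}$ are each a unitary map composed with the exponential of a field of norm $o(1)$. In particular they have bounded derivatives on $B(F_y(y),5)$. They differ by $O(\eta)$ on $F_y(B(x,3)\cap B(y,3))$, which contains a unit ball. Thus Lemma~\ref{lem:log} gives
\begin{align*}
g^a_{xy}=\exp X^a\circ g,\qquad\norm{X^a}_{F_x(x)}\leq C\eta.
\end{align*}
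Put $X=\sum_a\psi_a(y)X^a$. Expanding to first order about $F_y$ and using \eqref{eq:exp}, we find on the overlap
\begin{align*}
\exp X\circ g\circ F'_y=\sum_a\psi_a(y)\,g^a_{xy}\circ F_y^a+O(\eta^2)=\sum_a\psi_a(y)F^a_x+O(\eta^2).
\end{align*}
On the other hand, by \eqref{eq:folner},
\begin{align*}
F'_x-\sum_a\psi_a(y)F^a_x=\sum_a\big(\psi_a(x)-\psi_a(y)\big)(F^a_x-F_x)=O(\eta/T).
\end{align*}
So the defect of the new atlas is at most $C\eta/T+C\eta^2$, with $C$ independent of $T$. Choose $T=T(d)$ so that $C/T\leq1/4$. This fixes $R$, and we then choose $\theta_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Take injective standard maps on the balls $B(x,10)$, and restrict them to $B(x,3)$. By Proposition~\ref{prop:charts} and Lemma~\ref{lem:unitary}, this gives a $\theta_1$-atlas with defect at most $\eta$, where $\theta_1,\eta\to0$ as $\epsilon\to0$. Take $\epsilon$ so small that $\theta_1+2C\eta\leq\min\{\theta,\theta_0\}$ and $\eta,\epsilon\leq\theta_0$.

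We can then apply Proposition~\ref{prop:halve} indefinitely. At the $j$-th step the charts move by at most $C2^{-j}\eta$, so they converge uniformly to a $\theta$-atlas. For fixed $x,y$, each transition map is a unitary map composed with the exponential of a small field. A subsequence of them converges, so the limit atlas is exact.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

For $p\neq0$, let $I(p)$ be the closed segment from $p$ to $p/\norm{p}$. We need one more elementary fact about the ball.

\begin{lemma}\label{lem:sep}
There is $c_1=c_1(d)>0$ such that the following holds when $\dist(p,p')=1$ and $r(p')\leq r(p)$. The $\abs{\cdot}_p$-distance from $I(p)$ to $p'$ is at least $c_1$. If $r(p')=r(p)$, then so is the $\abs{\cdot}_p$-distance from $I(p)$ to $I(p')$.
\end{lemma}

\begin{proof}
Note that $r(p)\geq1/2$. A point of $I(p)$ at distance $t$ from $p$ has distance at least $\max\{t,1-t\}\geq1/2$ from $p'$. This gives the first assertion.

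For the second, write $p=te_1$ and $p'=t\omega$ with $\norm{\omega}=1$. Suppose that $\abs{t_1e_1-t_2\omega}_p$ is small for some $t_1,t_2\in[t,1]$. By \eqref{eq:norm}, $\operatorname{Re}\omega_1>0$, and both $\abs{\operatorname{Im}\omega_1}/\rho(p)$ and $\norm{\omega'}^2/\rho(p)$ are small. Since $1-\operatorname{Re}\omega_1\leq\abs{\operatorname{Im}\omega_1}^2+\norm{\omega'}^2$, it follows that $\abs{p-p'}_p$ is small. This contradicts $\dist(p,p')=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ be large in terms of $d$ and $\delta$, and let $R=2L+10$. By Theorem~\ref{thm:exact}, $M$ has an exact $o(1)$-atlas $\{F_x\}$. Here $o(1)$ refers to $\epsilon\to0$ with $L$ fixed. Write
\begin{align*}
p_x=F_x(x),\qquad N_x=\{Z\in\Cb^d:\abs{Z-p_x}_{p_x}\leq2\}.
\end{align*}

Apply Lemma~\ref{lem:develop} with $a=x$, $\eta=0$ and radius $R+1$. The maps $f_y$ glue to one map, which is within $o(1)$ of an injective standard map. So $F_x$ extends to an injective $o(1)$-standard map on $B(x,R)$. Moreover, for $x'\in B(x,R)$ we have $F_x=g\circ F_{x'}$ near $x'$, where the $G$-map $g$ is a unitary map composed with the exponential of a field of norm $o(1)$. In particular $g$ is defined on $N_{x'}$, and is $2$-Lipschitz there from $\abs{\cdot}_{p_{x'}}$ to $\abs{\cdot}_{F_x(x')}$.

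\medskip
\noindent\textbf{Claim 1.} If $x\in[o,y]$, then $F_x$ continues analytically along $[x,y]$, with values in $N_x$.

\medskip
\noindent\emph{Proof of Claim 1.} Suppose that $\dist(x,y)\leq L$. By (b), $p_x$ is within $o(1)$ of $[0,F_x(y)]$. So $\abs{F_x(y)-p_x}_{p_x}\leq3/2$ by \eqref{eq:contract}.

Otherwise let $x'\in[x,y]$ be at distance $L$ from $x$, and let $g$ be as above. By \eqref{eq:contract} again, $g$ is $6e^{-L}$-Lipschitz from $(N_{x'},\abs{\cdot}_{p_{x'}})$ to $(\Cb^d,\abs{\cdot}_{p_x})$. Hence
\begin{equation}\label{eq:tail}
g(N_{x'})\subset\{Z:\abs{Z-F_x(x')}_{p_x}\leq12e^{-L}\}\subset N_x.
\end{equation}
The Claim follows by induction on $\lceil\dist(x,y)/L\rceil$.

\medskip
Thus $F_o$ continues along every geodesic issuing from $o$. Since $\exp_o$ is a diffeomorphism, this defines a holomorphic map $F:M\to\Cb^d$. By \eqref{eq:tail}, $F(M)\subset(1+12e^{-L})\Bb$. Also $F(M)\supset B(0,L)$ and $F(o)=o(1)$.

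Composing the contractions above, we see that the part of a ray from $o$ beyond distance $kL$ has an image of diameter at most $4(6e^{-L})^k$. So $F$ extends continuously to $\overline M$. For the same reason, Claim 1 also holds for $y\in\overline M$.

Near any point $x$, the map $F$ is a $G$-map composed with $F_x$. So there is $\gamma_x\in G$ with
\begin{equation}\label{eq:gamma}
\pi\circ F_x=\gamma_x\circ\pi\circ F
\end{equation}
near $x$. This identity persists under analytic continuation of $F_x$, and passes to the limit along rays.

\medskip
\noindent\textbf{Claim 2.} $F$ is injective on $\overline M$.

\medskip
\noindent\emph{Proof of Claim 2.} Suppose that $F(y)=F(y')$, where $y\neq y'$ and $r(y)\geq r(y')$. Let $c,c'$ be the unit speed geodesics from $o$ to $y,y'$, each kept constant after it reaches its endpoint.

Suppose first that $\dist(c(t),c'(t))<1$ for all $t$. Then $y,y'\in M$ and $\dist(y,y')<1$. If $r(y)\leq L$, this contradicts the injectivity of $F$ on $B(o,R)$. If $r(y)>L$, then \eqref{eq:gamma} gives $F_y(y')=\pm F_y(y)$. The plus sign is excluded by injectivity, and the minus sign because antipodal points this far from $0$ are far apart.

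So there is a first time $t_0$ at which $x=c(t_0)$ and $x'=c'(t_0)$ are at distance $1$. Then $r(x)=t_0$, and either $r(x')=t_0$ or $x'=y'$. Put $a=o$ if $t_0\leq L$, and $a=x$ otherwise. Let $p=F_a(x)$ and $p'=F_a(x')$.

The points $c(t_0+L)$ and $c'(t_0+L)$ lie in $B(a,R)$. By Claim 1 and the relation between charts, $F_a$ continues from these points along $c$ and $c'$. Let $Z$ and $\tilde Z$ be its values at $y$ and $y'$. By (b) and the estimate leading to \eqref{eq:tail}, $Z$ is within $Ce^{-L}+o(1)$ of $I(p)$ in the norm $\abs{\cdot}_p$. If $x'=y'$, then $\tilde Z=p'$. Otherwise $\tilde Z$ is within $Ce^{-L}+o(1)$ of $I(p')$.

The hypotheses of Lemma~\ref{lem:sep} hold after moving $p$ and $p'$ by $o(1)$. So $Z\neq\tilde Z$, provided that $L$ is large and $\epsilon$ is small. If $a=o$, then $Z=F(y)$ and $\tilde Z=F(y')$, a contradiction. If $a=x$, then \eqref{eq:gamma} gives $\tilde Z=-Z$. But in this case $r(p)\geq L-1$, so $Z$ and $\tilde Z$ are both within Euclidean distance $Ce^{-L}$ of $p$. This is again a contradiction, and the Claim is proved.

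\medskip
So $F$ is a biholomorphism onto a bounded domain, and a homeomorphism from the compact space $\overline M$ onto the closure of that domain. If $L$ is large, then a translation and a dilation close to the identity give (1).
\end{proof}

\section{Proof of Theorem~\ref{thm:examples}}\label{sec:examples}

We change the cone angle along a totally geodesic divisor, as in \cite{MS80,GT87,Zhe96}. To make the change small, we replace a reflection of large order $k$ by one of order $k+1$.

\begin{proposition}\label{prop:orbifold}
For every $d\geq2$ and $\epsilon>0$ there is a simply connected $\epsilon$-pinched K\"ahler manifold $M$ of dimension $d$ which is not biholomorphic to $\Bb$ and has a cocompact discrete group of holomorphic isometries.
\end{proposition}

\begin{proof}
Let $k\geq5$ be prime and let $\xi=e^{2\pi i/k}$. Choose an algebraic integer $\alpha>0$ in the real subfield of $\mathbb Q(\xi)$ which is negative under all the other embeddings of that subfield. The unitary group over $\mathbb Z[\xi]$ of the form $\abs{x_1}^2+\dots+\abs{x_d}^2-\alpha\abs{x_0}^2$ gives a cocompact lattice $\Lambda\leq\Aut(\Bb)$ \cite{BHC62}. It contains the reflection $S(Z)=(\xi Z_1,Z')$, whose mirror is $D=\{Z_1=0\}$.

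Since $\Lambda$ is cocompact and residually finite, it has a normal subgroup $\Lambda_0$ of finite index whose non-trivial elements move every point by more than $4$. Let $\Lambda_1=\Lambda_0\langle S\rangle$. If $\gamma\in\Lambda_0$ and $\gamma D\neq D$, then $\gamma S\gamma^{-1}S^{-1}$ is a non-trivial element of $\Lambda_0$. So $\dist(D,\gamma D)>2$. Therefore the distinct $\Lambda_1$-translates of the tube
\begin{align*}
\Tc=\{\tau<1/2\},\qquad\tau=\frac{\abs{Z_1}^2}{1-\norm{Z'}^2}=\tanh^2\dist(\cdot,D),
\end{align*}
are disjoint. The stabilizer $\Lambda_D$ of $D$ in $\Lambda_1$ acts cocompactly on $D$.

Put $\beta=k/(k+1)$, and introduce a coordinate $w$ by $w^{k+1}=Z_1^k$. Define
\begin{align*}
\Tc'=\{(w,Z'):\norm{Z'}<1,\ t<2^{-\beta}\},\qquad t=\frac{\abs{w}^2}{(1-\norm{Z'}^2)^\beta}=\tau^\beta.
\end{align*}
An automorphism of $\Bb$ preserving $D$ has the form $(j(Z')Z_1,\phi(Z'))$, with $j$ non-vanishing. It has $k+1$ lifts $(j^\beta w,\phi)$ to $\Tc'$, and these preserve $t$. Let $\Lambda'_D$ be the group of all lifts of elements of $\Lambda_D$. The orbifolds $\Lambda_D\backslash\Tc$ and $\Lambda'_D\backslash\Tc'$ agree away from $D$. Replacing the first by the second in $\Lambda_1\backslash\Bb$ gives a compact complex orbifold $\mathcal O$.

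Fix a smooth function $\chi$ on $[0,1)$ which equals $1$ near $0$ and vanishes for $t\geq1/4$. On $\Tc'$ consider the potential
\begin{align*}
-\log(1-\norm{Z'}^2)-\chi(t)\log(1-t)-(1-\chi(t))\log(1-t^{1/\beta}).
\end{align*}
It is smooth, and for $t\geq1/4$ it equals the potential $\log(1/\rho)$ of $\Bb$. Its complex Hessian is invariant under all the lifts above, which act transitively on $\{w=0\}$. As $k\to\infty$, it converges smoothly to $-\log(1-\abs{w}^2-\norm{Z'}^2)$ near the compact set $\{Z'=0,\ \abs{w}^2\leq2/3\}$. So for large $k$ we obtain an $\epsilon$-pinched K\"ahler metric on $\mathcal O$.

We may assume that this metric has negative sectional curvature. A complete Riemannian orbifold of non-positive curvature is developable \cite[Chapter III.$\mathcal G$]{BH99}. Thus $\mathcal O=\Gamma\backslash M$, where $M$ is a simply connected $\epsilon$-pinched manifold and $\Gamma$ is discrete.

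Suppose that $M$ is biholomorphic to $\Bb$. The tube $\Tc'$ lifts to $M$, which gives a $\Lambda'_D$-equivariant local biholomorphism $\Theta:\Tc'\to\Bb$. The complete totally geodesic hypersurface $\{w=0\}$ is mapped biholomorphically onto the fixed set of a reflection of order $k+1$. After composing with an automorphism of $\Bb$, we have $\Theta(0,Z')=(0,Z')$ and $\Theta_1=f(Z')w+O(w^2)$, where $f$ does not vanish.

Both $\tau\circ\Theta$ and $t$ are $\Lambda'_D$-invariant. Hence the limit of their ratio along $\{w=0\}$, namely
\begin{align*}
\abs{f(Z')}^2(1-\norm{Z'}^2)^{\beta-1},
\end{align*}
is invariant under a cocompact group. It therefore attains a maximum. But its logarithm is strictly plurisubharmonic, because $\beta<1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Take $M$ and $\Gamma$ from Proposition~\ref{prop:orbifold} with $\epsilon=\epsilon(d,\delta)$, and let $\Omega$ be the domain given by Theorem~\ref{thm:main}. Then (1) holds. The group $\Gamma$ acts properly and cocompactly on the negatively curved manifold $M$, so it is Gromov hyperbolic. This gives (2).

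If $\Omega$ were symmetric, its Bergman metric would be quasi-isometric to $\Gamma$. It would then contain no flat plane, so $\Omega$ would have rank one and be biholomorphic to $\Bb$. Proposition~\ref{prop:orbifold} excludes this, which proves (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ber60} M. Berger, \emph{Pincement riemannien et pincement holomorphe}, Ann. Scuola Norm. Sup. Pisa \textbf{14} (1960), 151--159.

\bibitem{BC00} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. \textbf{235} (2000), 1--10.

\bibitem{Bla85} J. Bland, \emph{On the existence of bounded holomorphic functions on complete K\"ahler manifolds}, Invent. Math. \textbf{81} (1985), 555--566.

\bibitem{BHC62} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. \textbf{75} (1962), 485--535.

\bibitem{BGZ} F. Bracci, H. Gaussier and A. Zimmer, \emph{The geometry of domains with negatively pinched K\"ahler metrics}, arXiv, 2018.

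\bibitem{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CY75} S.Y. Cheng and S.T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975), 333--354.

\bibitem{Del98} H. Delin, \emph{Pointwise estimates for the weighted Bergman projection kernel in $\Cb^n$, using a weighted $L^2$ estimate for the $\db$ equation}, Ann. Inst. Fourier \textbf{48} (1998), 967--997.

\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{Fra89} S. Frankel, \emph{Complex geometry of convex domains that cover varieties}, Acta Math. \textbf{163} (1989), 109--149.

\bibitem{Fra91} S. Frankel, \emph{Applications of affine geometry to geometric function theory in several complex variables I}, Proc. Sympos. Pure Math. \textbf{52}, Part 2 (1991), 183--208.

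\bibitem{GW79} R. Greene and H. Wu, \emph{Function theory on manifolds which possess a pole}, Lecture Notes in Math. \textbf{699}, Springer, 1979.

\bibitem{GT87} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. \textbf{89} (1987), 1--12.

\bibitem{GK98} M. Guysinsky and A. Katok, \emph{Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations}, Math. Res. Lett. \textbf{5} (1998), 149--163.

\bibitem{MS80} G.D. Mostow and Y.T. Siu, \emph{A compact K\"ahler surface of negative curvature not covered by the ball}, Ann. of Math. \textbf{112} (1980), 321--360.

\bibitem{OAI26} OpenAI, \emph{A negatively pinched K\"ahler threefold without bounded holomorphic coordinates}, preprint, September 2026, github.com/openai/math.

\bibitem{WY20} D. Wu and S.T. Yau, \emph{Invariant metrics on negatively pinched complete K\"ahler manifolds}, J. Amer. Math. Soc. \textbf{33} (2020), 103--133.

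\bibitem{Wu67} H. Wu, \emph{Normal families of holomorphic mappings}, Acta Math. \textbf{119} (1967), 193--233.

\bibitem{Yau82} S.T. Yau, \emph{Problem section}, Seminar on Differential Geometry, Ann. of Math. Stud. \textbf{102} (1982), 669--706.

\bibitem{Yeu09} S.-K. Yeung, \emph{Geometry of domains with the uniform squeezing property}, Adv. Math. \textbf{221} (2009), 547--569.

\bibitem{Yu00} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. \textbf{139} (2000), 201--240.

\bibitem{Zha17} L. Zhang, \emph{Intrinsic derivative, curvature estimates and squeezing function}, Sci. China Math. \textbf{60} (2017), 1149--1162.

\bibitem{Zhe96} F. Zheng, \emph{Examples of non-positively curved K\"ahler manifolds}, Comm. Anal. Geom. \textbf{4} (1996), 129--160.

\end{thebibliography}

\end{document}
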